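\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theAlph}{Theorem}
\renewcommand{\thetheAlph}{\Alph{theAlph}}
\newtheorem{corAlph}[theAlph]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{sett}[theo]{Setting}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{qu}[theo]{Question}

\begin{document}
\title{Characterization of products of ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth subvarieties of general type of an abelian variety $A$ with any given holomorphic Euler characteristic $\chi$. If every simple factor of $A$ has dimension at least $3\chi^2+2\chi$, we classify them: they are \'etale covers of products of ample divisors, and at most $\log_2\chi$ of the factors are not theta divisors. For arbitrary $A$, such a subvariety is either a flat family of ample divisors over a smooth base, or is fibred by varieties of dimension bounded in terms of $\chi$.
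\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth subvariety of general type of a complex abelian variety $A$. By a theorem of Ein--Lazarsfeld \cite{EL}, the integer $\chi=\chi(X,\omega_X)$ is positive. It bounds neither the dimension nor the codimension of $X$. Indeed, take smooth ample divisors $D_i\subset A_i$ and an isogeny $u:A\to A_1\times\dots\times A_r$. Then $X=u^{-1}(D_1\times\dots\times D_r)$ has
\begin{equation}\tag{$*$}\label{eq:chi}
\chi=\deg u\cdot\prod_{i=1}^r h^0(A_i,\cO(D_i)).
\end{equation}

For $\chi=1$ the subvarieties are known. Beauville \cite{Be} and Hacon--Pardini \cite{HP} characterized products of curves of genus $2$, and Hacon \cite{Ha} and Pareschi \cite{Pa} characterized theta divisors. Jiang--Lahoz--Tirabassi \cite{JLT} then proved that a normal subvariety whose desingularization has $\chi=1$ is a product of theta divisors.

For larger $\chi$, the general results are inequalities. Pareschi--Popa \cite{PP} showed that $\chi\geq q(X)-\dim X$ when $X$ has no irregular fibrations. Lazarsfeld--Popa \cite{LP} related the borderline cases to the existence of vector bundles of small rank on projective spaces. Recent classification results, such as \cite{DJZ,DL}, concern surfaces.

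We prove a classification for every value of $\chi$, in any dimension and codimension, under the assumption that $A$ has no factor of small dimension.

\begin{theAlph}\label{thmA}
Let $X$ be a smooth subvariety of general type which generates an abelian variety $A$, and let $\chi=\chi(X,\omega_X)$. Assume that every non-zero abelian subvariety of $A$ has dimension at least $3\chi^2+2\chi$. Then there are an isogeny $u:A\to A_1\times\dots\times A_r$ and smooth ample divisors $D_i\subset A_i$ such that
\[X=u^{-1}(D_1\times\dots\times D_r).\]
\end{theAlph}

In particular $X$ is a complete intersection. Formula \eqref{eq:chi} lists the possibilities for each $\chi$.

\begin{corAlph}\label{corB}
In Theorem \ref{thmA}, at most $\log_2\chi$ of the $D_i$ are not theta divisors. If $\chi$ is prime, then $X$ is one of the following:
\begin{enumerate}
\item the product of a divisor $D$ with $h^0(\cO(D))=\chi$ and of some theta divisors;
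\item a cyclic \'etale cover of degree $\chi$ of a product of theta divisors.
\end{enumerate}
\end{corAlph}

Theorem \ref{thmA} is deduced from the next result, which holds in every abelian variety.

\begin{theAlph}\label{thmC}
Let $X$ be a smooth subvariety of general type and of positive dimension which generates an abelian variety $A$, and let $\chi=\chi(X,\omega_X)$. There is an abelian subvariety $K\subset A$ such that the projection of $X$ onto its image $Y\subset A/K$ has positive dimensional fibres, and one of the following holds.
\begin{enumerate}
\item The general fibre has codimension $k\leq\chi$ in a translate of $K$, and $\dim K\leq(\chi+1)(3k-1)$.
\item The variety $Y$ is smooth of general type, or a point, and $X\to Y$ is a flat family of ample divisors $F$ in translates of $K$. Moreover,
\[h^0(\cO(F))\cdot\chi(Y,\omega_Y)\leq\chi.\]
\end{enumerate}
\end{theAlph}

These results fall short of a complete classification in two ways. Smoothness is used in an essential way, so the theorem of \cite{JLT} on normal subvarieties is not a special case. Also, we do not describe the fibrations in case (1) of Theorem \ref{thmC}; see Question \ref{qu}. Some assumption on $A$ is needed in Theorem \ref{thmA}, and the best possible bound is at least $\chi+2$ (Example \ref{ex:curve}).

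\subsection*{Notation}
We work over $\mathbb C$, and varieties are irreducible and reduced. A subvariety \emph{generates} $A$ if it lies in no translate of a proper abelian subvariety. By \cite[Thm.~10.9]{Ue}, a subvariety is of general type if and only if its stabilizer is finite. We count a point as being of general type. For any projective variety $Y$, we write $\chi(Y)$ for the Euler characteristic of the canonical bundle of a desingularization.

The dual of $A$ is $\widehat A$. For a morphism $a:X\to A$ from a smooth projective variety, put
\[V^i=\{Q\in\widehat A\mid H^i(X,\omega_X\otimes a^*Q)\neq0\},\qquad V^+=\bigcup_{i>0}V^i.\]
We omit pull-backs of elements of $\widehat A$ from the notation. If $X\subset A$ and $K\subset A$ is an abelian subvariety, then $X_K$ denotes the image of $X$ in $A/K$.

A vector bundle on $\bP^N$ is \emph{split} if it is a sum of line bundles. We write $H^i_*(\cF)=\bigoplus_tH^i(\bP^N,\cF(t))$.

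\subsection*{Plan of the paper}
Section \ref{sec:prelim} recalls generic vanishing, and gives a Barth--Lefschetz statement and a splitting criterion.

In Section \ref{sec:loci} we consider the derivative complex transversal to a component of $V^+$, following the method of \cite{EL,HP,LP,JLT}. It resolves a vector bundle of rank $\chi$ on a projective space. The main point is that, for a well chosen component, this complex agrees with a Koszul complex outside a range of degrees bounded in terms of $\chi$. If the projective space is large, the bundle must then split, and this forces the fibres to be divisors.

Section \ref{sec:div} treats fibrations in ample divisors and proves Theorem \ref{thmC}. Section \ref{sec:prod} proves Theorem \ref{thmA} by induction.

\section{Preliminaries}\label{sec:prelim}

\subsection{Generic vanishing}
We will use the following known results.

\begin{theo}\label{thm:gv}
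Let $X$ be smooth projective, and let $a:X\to A$ be generically finite onto its image.
\begin{enumerate}
\item \cite{GL1,GL2} For $i>0$, the locus $V^i$ is a finite union of translates of proper abelian subvarieties of $\widehat A$. In particular, $\chi(X)=h^0(X,\omega_X\otimes Q)$ for general $Q\in\widehat A$.
\item \cite{GL2}, \cite[Thm.~1.2]{EL} If $v\in H^1(A,\cO_A)$ is not tangent at $Q$ to any component of $V^i$, then cup product with $v$ gives an exact sequence
\[H^{i-1}(\omega_X\otimes Q)\to H^i(\omega_X\otimes Q)\to H^{i+1}(\omega_X\otimes Q).\]
\item \cite[Thm.~3]{EL} If $a(X)$ is of general type, then $\chi(X)>0$.
\end{enumerate}
\end{theo}

Conversely, a subvariety $Y\subset A$ which is not of general type has $\chi(Y)=0$, since it has a desingularization on which a non-zero abelian variety acts freely.

\begin{sett}\label{set}
Let $X\subset A$ be smooth and let $K\subset A$ be an abelian subvariety. Put $B=A/K$ and $f=\dim X-\dim X_K$. Let $\beta:\widetilde X\to\widetilde Y$ be a model of the Stein factorization of $X\to X_K$. Thus $\widetilde X$ and $\widetilde Y$ are smooth projective, $\widetilde X\to X$ is birational, $\beta$ has connected fibres, and $\widetilde Y\to X_K$ is generically finite.
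\end{sett}

By \cite[Thm.~2.1, Prop.~7.6]{Ko}, the sheaves $R^j\beta_*\omega_{\widetilde X}$ are torsion-free, they vanish for $j>f$, and the trace identifies $R^f\beta_*\omega_{\widetilde X}$ with $\omega_{\widetilde Y}$. By \cite[Thm.~2.2]{HP}, their twists by a general $Q\in\widehat B$ have no higher cohomology. For such $Q$, the Leray spectral sequence gives
\begin{equation}\label{eq:leray}
H^j(X,\omega_X\otimes Q)=H^0(\widetilde Y,R^j\beta_*\omega_{\widetilde X}\otimes Q).
\end{equation}
This space is zero for $j>f$, and it has dimension $\chi(\widetilde Y)$ for $j=f$.

\subsection{A Barth--Lefschetz statement}
A subvariety $F$ of an abelian variety $K$ is \emph{geometrically nondegenerate} if, for every abelian subvariety $K'\subset K$, the map $F\to K/K'$ is surjective or generically finite onto its image. By Debarre \cite[\S2]{De}, such an $F$ meets every subvariety of $K$ of dimension at least $\operatorname{codim}F$.

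\begin{lemm}\label{lem:barth}
Let $F\subset K$ be smooth and geometrically nondegenerate, of dimension $f$ and codimension $k\geq1$. Then $H^p(K,\cO_K)\to H^p(F,\cO_F)$ is bijective for $p\leq f-2k$.
\end{lemm}

\begin{proof}
The normal bundle $\mathcal N$ of $F$ is generated by $\Lie K$. The fibres of the resulting morphism from $\bP(\mathcal N)$ to a projective space are the zero loci on $F$ of the non-zero $1$-forms of $K$.

Suppose that one of these loci contains a subvariety $Z$ of dimension $k$. The $1$-form is then a nowhere vanishing section of $\mathcal N^\vee|_Z$, so
\[[F]\cdot[Z]=c_k(\mathcal N)\cdot[Z]=0.\]
But a general translate of $Z$ meets $F$ in a non-empty finite set, which is a contradiction. Hence $\mathcal N$ is $(k-1)$-ample.

Sommese's theorem \cite{So} states that, if $\mathcal N$ is $\kappa$-ample, then $\pi_j(K,F)=0$ for $j\leq f-k-\kappa+1$. Therefore $H^p(K,\mathbb C)\to H^p(F,\mathbb C)$ is bijective for $p\leq f-2k$. We conclude by the Hodge decomposition.
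\end{proof}

\subsection{Short complexes on projective space}
The following criterion is in the spirit of the results of Mohan Kumar--Peterson--Rao on monads \cite{MPR}.

\begin{lemm}\label{lem:short}
Let $M^\bullet$ be a complex of split bundles on $\bP^N$, $N\geq1$, concentrated in degrees $[a,a+\lambda]$. Assume that its only non-zero cohomology sheaf is a vector bundle $\cF$ of rank $r$, in degree $0$. If $(r+1)\lambda\leq N$, then $\cF$ is split.
\end{lemm}

\begin{proof}
After removing a contractible summand, we may assume that $M^\bullet$ is \emph{minimal}, that is, its differentials are matrices of forms of positive degree.

Let $E^\bullet$ be the summand of $(M^\bullet)^{\otimes(r+1)}$ on which the symmetric group, acting with the Koszul sign rule, acts by the sign character. As a sheaf,
\begin{equation}\label{eq:wedge}
\bigoplus_jE^j=\bigoplus_{i=0}^{r+1}\Lambda^iM^{\rm even}\otimes S^{r+1-i}M^{\rm odd}.
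\end{equation}
So $E^\bullet$ is a minimal complex of split bundles, concentrated in an interval of length $(r+1)\lambda\leq N$. Locally, $M^\bullet$ is the sum of $\cF$ and a contractible complex. Since $\Lambda^{r+1}\cF=0$, the complex $E^\bullet$ is exact.

The spectral sequence with first page $H^q_*(E^p)$ therefore converges to zero. Only the rows $q=0$ and $q=N$ can be non-zero. A differential between them would raise $p$ by $N+1$, so there is none. Hence $H^0_*(E^\bullet)$ is a bounded, exact, minimal complex of graded free modules. By Nakayama's lemma it is zero.

Now \eqref{eq:wedge} gives $M^{\rm odd}=0$. All differentials of $M^\bullet$ vanish, and $\cF=M^0$.
\end{proof}

We will also use the theorem of Evans--Griffith \cite{EG}: a vector bundle of rank $r<N$ on $\bP^N$ with $H^i_*=0$ for $0<i<r$ is split.

\section{Fibrations attached to the cohomological support loci}\label{sec:loci}

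In this section $X\subset A$ is as in Theorem \ref{thmC}. For an abelian subvariety $K\subset A$, let
\[c(K)=\dim K-(\dim X-\dim X_K)\]
be the codimension of the general fibre of $X\to X_K$ in the corresponding translate of $K$. If $K\neq0$, then $c(K)\geq1$, because $X$ has finite stabilizer.

\subsection{Choice of a component}

\begin{lemm}\label{lem:choice}
There is an abelian subvariety $K\subset A$ such that:
\begin{enumerate}
\item $\widehat{A/K}$ is an irreducible component of $V^+$;
\item each component of a very general fibre of $X\to X_K$ has positive dimension and is geometrically nondegenerate in a translate of $K$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider the abelian subvarieties $K_0$ such that $c(K_0)<\dim K_0$ and $X_{K_0}$ is of general type. One of them is $A$. Choose a minimal one. We claim that
\begin{equation}\label{eq:c}
c(K')=\dim K'\quad\text{or}\quad c(K')=c(K_0),\qquad\text{for every }K'\subset K_0.
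\end{equation}
Assume that $c(K')<\dim K'$, and let $K''/K'$ be the neutral component of the stabilizer of $X_{K'}$. Its image in $A/K_0$ stabilizes $X_{K_0}$, so $K''\subset K_0$. The variety $X_{K''}$ has finite stabilizer, and $c(K'')=c(K')<\dim K''$. By minimality $K''=K_0$, which proves \eqref{eq:c}.

By \eqref{eq:leray} and Theorem \ref{thm:gv}(3), we have $\widehat{A/K_0}\subset V^+$. Take an irreducible component of $V^+$ which contains it. By Theorem \ref{thm:gv}(1), this component is $\widehat{A/K}$ for some $K\subset K_0$. By \eqref{eq:leray}, the fibres of $X\to X_K$ have positive dimension. Thus $c(K)=c(K_0)$, by \eqref{eq:c}.

Let $F$ be a component of a very general fibre. There are only countably many abelian subvarieties $K'\subset K$. So, for each of them, the general fibre of the map from $F$ to its image in $A/K'$ has dimension $\dim K'-c(K')$. If $c(K')=\dim K'$, this map is generically finite. If $c(K')=c(K)$, its image is a translate of $K/K'$. By \eqref{eq:c}, there is no other case.
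\end{proof}

\subsection{The derivative complex}

\begin{prop}\label{prop:main}
Let $K$ be as in Lemma \ref{lem:choice} and put $k=c(K)$. Then $k\leq\chi$. If moreover $\dim K>(\chi+1)(3k-1)$, then the general fibre of $X\to X_K$ is a smooth ample divisor in a translate of $K$, and $\chi(X_K)>0$.
\end{prop}

\begin{proof}
We use Setting \ref{set}. Put $N=\dim K-1$, so that $1\leq f=N+1-k\leq N$. Choose a complement $W$ of $H^1(B,\cO_B)$ in $H^1(A,\cO_A)$. It restricts isomorphically onto $H^1(K,\cO_K)$. Let $\bP^N$ be the space of lines in $W$. Fix a general $Q\in\widehat B$ and put $H^j=H^j(X,\omega_X\otimes Q)$.

Near $Q$, the locus $V^+$ coincides with $\widehat B$. By Theorem \ref{thm:gv}(2), the cup product complex
\[C^\bullet:\qquad H^0\otimes\cO\to H^1\otimes\cO(1)\to\dots\to H^f\otimes\cO(f)\]
on $\bP^N$ is fibrewise exact in positive degrees. Its cohomology in degree $0$ is thus a vector bundle $\cF$ of rank $\chi$. Let $\ell$ be the largest index with $H^\ell\neq0$. Then $1\leq\ell\leq f$.

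\smallskip
\noindent{\bf Step 1.} \emph{We have $k\leq\chi$. If $\cF$ is split, then $k=1$ and $\ell=f$.}

The proof of the inequality is that of \cite{PP,LP}. If $\ell=N$, then $k=1$ and $\ell=f$, and there is nothing to prove.

Assume that $\ell<N$. For $i<N$, the module $H^i_*(\cF)$ is the $i$-th cohomology of the complex $H^0_*(C^\bullet)$. The differentials of this complex are linear, so $H^\ell_*(\cF)\neq0$ and $\cF$ is not split. Moreover $H^i_*(\cF)=0$ for $\ell<i<N$. By duality, $H^i_*(\cF^\vee)=0$ for $0<i<N-\ell$. The theorem of Evans--Griffith gives $\chi\geq N-\ell+1\geq k$.

\smallskip
\noindent{\bf Step 2.} \emph{For $0\leq p\leq f-2k$, cup product gives an isomorphism}
\[\psi^{f-p}:H^{f-p}\longrightarrow\Hom(\Lambda^pW,H^f).\]

By \eqref{eq:leray}, it is enough to prove that the cup product map
\[\Psi:R^{f-p}\beta_*\omega_{\widetilde X}\longrightarrow(\Lambda^pW)^\vee\otimes\omega_{\widetilde Y}\]
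is an isomorphism of sheaves. Let $\widetilde F$ be a very general fibre of $\beta$. It is birational to a smooth geometrically nondegenerate subvariety of $K$. By Lemma \ref{lem:barth}, the map $\Lambda^pW\to H^p(\widetilde F,\cO_{\widetilde F})$ is bijective. The fibre of $\Psi$ at the corresponding point is its Serre dual. So $\Psi$ is generically bijective. Its source is torsion-free, hence it is injective.

To prove surjectivity, let $\kappa\in H^1(\widetilde X,\Omega^1_{\widetilde X})$ be a K\"ahler class, and view $\Lambda^p\overline W$ as a space of holomorphic $p$-forms on $A$. Take $\eta\in\Lambda^p\overline W$ and a local section $s$ of $\omega_{\widetilde Y}$. Then $\beta^*s\wedge\eta\wedge\kappa^{f-p}$ is a local section of $R^{f-p}\beta_*\omega_{\widetilde X}$. Up to a fixed non-zero constant, its image under $\Psi$ is
\[w\longmapsto\Big(\int_{\widetilde F}w\wedge\eta\wedge\kappa^{f-p}\Big)\,s.\]
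The integral does not depend on the smooth fibre $\widetilde F$. By the Hodge--Riemann relations, it is a perfect pairing between $\Lambda^pW$ and $\Lambda^p\overline W$. Thus $\Psi$ is surjective.

\smallskip
\noindent{\bf Step 3.} \emph{If $\dim K>(\chi+1)(3k-1)$, then $\cF$ is split.}

For $-k\leq j\leq f$, put
\[G^j=\Hom(\Lambda^{f-j}W,H^f)\otimes\cO(j).\]
Define a differential which, over a vector $v\in W$, sends $\varphi$ to the map $w\mapsto\varphi(w\wedge v)$. Since $\dim W=f+k$, the complex $G^\bullet$ is a full Koszul complex tensored with $H^f$. In particular it is exact.

Cup product defines a morphism of complexes $\psi:C^\bullet\to G^\bullet$. By Step 2, it is an isomorphism in all degrees $j\geq2k$. Let $\overline\psi$ be the morphism obtained by dividing both complexes by their subcomplexes of terms of degree at least $2k$. The cones of $\psi$ and $\overline\psi$ are quasi-isomorphic. As $G^\bullet$ is exact, the complex
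\[M^\bullet=\operatorname{Cone}(\overline\psi)[-1]\]
is quasi-isomorphic to $C^\bullet$, hence to $\cF$. It consists of split bundles and is concentrated in degrees $[-k+1,2k]$. This interval has length $3k-1$, and $(\chi+1)(3k-1)\leq N$. So Lemma \ref{lem:short} applies.

\smallskip
\noindent{\bf Step 4.} \emph{Conclusion.}

Assume that $\dim K>(\chi+1)(3k-1)$. By Steps 1 and 3, we have $k=1$ and $\chi(\widetilde Y)=\dim H^f>0$. A geometrically nondegenerate divisor has finite stabilizer, so it is ample. Two ample divisors in $K$ always meet, and the general fibre of $X\to X_K$ is smooth. Hence this fibre is irreducible. It follows that $\widetilde Y$ is birational to $X_K$, and $\chi(X_K)>0$.
\end{proof}

\section{Fibrations in ample divisors}\label{sec:div}

In this section $X\subset A$ is smooth, and $K\subset A$ is an abelian subvariety of dimension at least $2$. Put $B=A/K$ and $Y=X_K$. We assume that the general fibre of $X\to Y$ is an ample divisor in a translate of $K$. Let $L$ be a line bundle on $K$ in the class of this divisor, and let $\delta=h^0(K,L)$.

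We first move all the fibres into a single linear system.

\begin{lemm}\label{lem:straight}
There are an abelian variety $C$, a homomorphism $q:K\times C\to A$ extending the inclusion of $K$, and a smooth subvariety $X'\subset K\times C$, with image $Z\subset C$, such that:
\begin{enumerate}
\item $q$ induces a finite \'etale map $X'\to X$, of some degree $d$;
\item the general fibre of $X'\to Z$ is a member of $|L|$;
\item $\chi(Z)=d\,\chi(Y)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose an abelian subvariety $B'\subset A$ such that the sum $K\times B'\to A$ is an isogeny. Let $X_1$ be a component of the preimage of $X$, and let $Y_1$ be its image in $B'$. For general $b\in Y_1$, the fibre $F_b\subset K$ of $X_1$ is a translate of a fibre of $X\to Y$.

The rational map $b\mapsto\cO(F_b)\otimes L^{-1}$ from $Y_1$ to $\widehat K$ induces a rational map $g$ on $X_1$. It is a morphism, because $X_1$ is smooth. Let $\phi_L:K\to\widehat K$ be the isogeny defined by $L$, and let $X_2$ be a component of
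\[\{(x,b,t)\in X_1\times K\mid\phi_L(t)=g(x,b)\}.\]
For a general point of $X_2$ we have $F_b+t\in|L|$. Put $C=B'\times K$. Let $X'$ be the image of $X_2$ under the automorphism $(x,b,t)\mapsto(x+t,b,t)$, and put $q(x,b,t)=x-t+b$. Then (1) and (2) hold.

The general fibre of $X'\to Z$ maps isomorphically onto a fibre of $X\to Y$. So $Z\to Y$ is generically finite of degree $d$. A smooth model of $Z$ is obtained from a smooth model of $Y$ by pulling back first $B'\to B$ and then $\phi_L$, and taking components. It is therefore an \'etale cover of degree $d$, which gives (3).
\end{proof}

\begin{prop}\label{prop:ineq}
We have $\delta\cdot\chi(Y)\leq\chi(X)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:straight}, it is enough to show that $\delta\cdot\chi(Z)\leq\chi(X')$. Choose a desingularization $\widetilde Z\to Z$ on which the rational map $Z\dashrightarrow|L|$ becomes a morphism, and let $M$ be the pull-back of $\cO(1)$. The universal divisor pulls back to a divisor $\mathcal X\in|L\boxtimes M|$ on $K\times\widetilde Z$. It is flat over $\widetilde Z$ with integral general fibre, so it is integral. Its dualizing sheaf is the restriction of $L\boxtimes(\omega_{\widetilde Z}\otimes M)$.

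The morphism $\mathcal X\to X'$ is proper and birational. As $X'$ is smooth, it is an isomorphism over the complement of a subset of codimension at least $2$. Hence twisted sections of $\omega_{\mathcal X}$ give twisted sections of $\omega_{X'}$. For general $P\in\widehat K$ and $Q\in\widehat C$, we get
\begin{align*}
\chi(X')=h^0(X',\omega_{X'}\otimes P\otimes Q)&\geq h^0(\mathcal X,\omega_{\mathcal X}\otimes P\otimes Q)\\
&\geq h^0(K,L\otimes P)\cdot h^0(\widetilde Z,\omega_{\widetilde Z}\otimes M\otimes Q)\\
&\geq\delta\cdot\chi(Z).
\end{align*}
The second inequality holds because $H^0(K,P)=0$, so that restriction to $\mathcal X$ is injective on sections. The third holds because $M$ has a non-zero section.
\end{proof}

If $\delta$ is small, then $|L|$ has base points. This is what makes the base smooth.

\begin{prop}\label{prop:flat}
Assume that $\delta\leq\dim K$. Then $Y$ and $Z$ are smooth, $Z\to Y$ is \'etale, and $X'$ is the pull-back of the universal divisor by a morphism $\mu:Z\to|L|$. In particular, $X\to Y$ is a flat family of ample divisors.
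\end{prop}

\begin{proof}
Let $\theta_1,\dots,\theta_\delta$ be a basis of $H^0(K,L)$. Since $L$ is ample and $\delta\leq\dim K$, these sections have a common zero $x_0$. Then $\{x_0\}\times Z\subset X'$.

\smallskip
\noindent{\bf Step 1.} \emph{The variety $Z$ is smooth, and $\mu$ exists.}

The map $(x,z)\mapsto(x_0,z)$ is a retraction of $X'$ onto $\{x_0\}\times Z$. Along this subvariety, its differential is an idempotent endomorphism of $T_{X'}$, whose image at each point is the Zariski tangent space of $Z$. An idempotent has constant rank, so $Z$ is smooth.

Thus $X'$ is a Cartier divisor in $K\times Z$. By the seesaw principle, it has an equation $\sum u_j(z)\theta_j(x)=0$, where the $u_j$ are sections of a line bundle on $Z$. If they had a common zero $z$, then $X'$ would be singular at $(x_0,z)$. So they define the morphism $\mu$. In particular $X'\to Z$ is flat. Denote its fibres by $F_z$.

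\smallskip
\noindent{\bf Step 2.} \emph{The map $Z\to B$ is unramified.}

Suppose that a non-zero vector $\xi\in T_zZ$ maps to zero in $\Lie B$. Then $dq(0,\xi)\in\Lie K$. The vector $\zeta=(-dq(0,\xi),\xi)$ lies in the kernel of $dq$, and it is tangent to $K\times Z$ at every point of $K\times\{z\}$.

The derivative of the equation of $X'$ along $\zeta$ is a section of $L|_{F_z}$. It vanishes somewhere, since $L$ is ample and $\dim F_z>0$. At such a point $\zeta$ is tangent to $X'$. This is impossible, as $X'\to X\subset A$ is unramified.

\smallskip
\noindent{\bf Step 3.} \emph{The variety $Y$ is smooth.}

By Step 2, the analytic germ of $Y$ at a point $y$ is the union of the smooth images of the germs $(Z,z)$, for $z$ over $y$. Let $z$ and $z'$ be two such points. The images of $F_z$ and $F_{z'}$ are ample divisors in the same translate of $K$, so they have a common point $p\in X$.

The map $X'\to X$ is \'etale and the map $X'\to Z$ is open. Hence a small neighbourhood of $p$ in $X$ projects onto a neighbourhood of $y$ in the branch defined by $z$, and also in the branch defined by $z'$. So the two branches coincide. Therefore $Y$ is smooth and $Z\to Y$ is \'etale. The last assertion follows from Step 1.
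\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $K$ as in Lemma \ref{lem:choice}, and assume that case (1) does not hold. By Proposition \ref{prop:main}, the general fibre is an ample divisor, $\dim K>2(\chi+1)$, and $\chi(Y)>0$. In particular, $Y$ is of general type. Proposition \ref{prop:ineq} gives $\delta\cdot\chi(Y)\leq\chi$. Hence $\delta\leq\chi<\dim K$, and Proposition \ref{prop:flat} gives case (2).
\end{proof}

\section{Products of ample divisors}\label{sec:prod}

It remains to show that $\mu$ is constant when $A$ has no small factor. We begin with an elementary lemma.

\begin{lemm}\label{lem:isog}
Let $F_i\subset K_i$ be smooth ample divisors, with $\dim K_i\geq2$, and let $v:\prod K_i\to A$ be an isogeny such that $X=v(\prod F_i)$ is smooth. Then $v^{-1}(X)=\prod F_i$. Moreover, there are an isogeny $u:A\to\prod A_i$ and smooth ample divisors $D_i\subset A_i$ with $X=u^{-1}(\prod D_i)$.
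\end{lemm}

\begin{proof}
The preimage $v^{-1}(X)$ is smooth, and its irreducible components are the translates of $\prod F_i$ by the elements of $\ker v$. Any two of them meet, by ampleness, so they coincide. Hence $\ker v\subset\prod\Gamma_i$, where $\Gamma_i$ is the finite stabilizer of $F_i$. Take $A_i=K_i/\Gamma_i$ and $D_i=F_i/\Gamma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $\dim X>0$. Put $m=3\chi^2+2\chi$. By Lemma \ref{lem:isog}, it is enough to prove that $X$ is the image of a product of smooth ample divisors under an isogeny. We argue by induction on $\dim A$.

Let $K$ be given by Theorem \ref{thmC}. Since $(\chi+1)(3\chi-1)=m-1$, case (1) is excluded. So we are in case (2), and $\delta\leq\chi<\dim K$. We use the notation of Section \ref{sec:div}. If $Y$ is a point, then $X$ is an ample divisor in $K=A$, and we are done.

Otherwise $Y$ is smooth of general type, it generates $B$, and $\chi(Y)\leq\chi$. Every non-zero abelian subvariety of $B$ has dimension at least $m$. By induction and Lemma \ref{lem:isog}, there is an isogeny
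\[B^\sharp=K_2\times\dots\times K_r\longrightarrow B\]
under which the preimage of $Y$ is a product $Y^\sharp=F_2\times\dots\times F_r$ of smooth ample divisors. Each $K_i$ has dimension at least $m\geq5$. By the Lefschetz hyperplane theorem and the K\"unneth formula, $\pi_1(Y^\sharp)=\pi_1(B^\sharp)$ and
\begin{equation}\label{eq:lef}
H^j(B^\sharp,\mathbb Q)\xrightarrow{\ \sim\ }H^j(Y^\sharp,\mathbb Q)\qquad\text{for }j\leq m-2.
\end{equation}
By Proposition \ref{prop:flat}, the map $Z\to Y$ is \'etale. After composing the isogeny with multiplication by a suitable integer, we may therefore assume that $Y^\sharp\to Y$ factors through $Z$.

Consider the composite $Y^\sharp\to Z\xrightarrow{\mu}|L|\simeq\bP^{\delta-1}$. By \eqref{eq:lef}, the pull-back of the hyperplane class is the restriction of a rational class $\nu$ of type $(1,1)$ on $B^\sharp$. Its $\delta$-th power vanishes on $Y^\sharp$. Since $2\delta\leq m-2$, we get $\nu^\delta=0$ on $B^\sharp$.

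So the Hermitian form of $\nu$ has rank less than $\delta$, and its kernel defines an abelian subvariety of $B^\sharp$ of codimension less than $\delta$. Non-zero quotients of $B^\sharp$ have dimension at least $m$, hence $\nu=0$. Thus $\mu$ is constant, and $X'=F_1\times Z$ for a smooth ample divisor $F_1\subset K$.

Finally, $B^\sharp$ is the Albanese variety of $Y^\sharp$, so the map $Y^\sharp\to Z\subset C$ extends to a morphism $B^\sharp\to C$. Consider the composite
\[K\times B^\sharp\longrightarrow K\times C\xrightarrow{\ q\ }A.\]
Up to a translation, it restricts to the inclusion on $K$ and induces the given isogeny $B^\sharp\to B$. It is therefore an isogeny followed by a translation. It maps $F_1\times F_2\times\dots\times F_r$ onto $X$. Translating the $F_i$ completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By adjunction, $\chi(D_i)=h^0(A_i,\cO(D_i))$. The Euler characteristic is multiplicative for products and for \'etale covers, so \eqref{eq:chi} holds. Both assertions follow, since $D_i$ is a theta divisor exactly when $h^0(A_i,\cO(D_i))=1$.
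\end{proof}

The following examples show what can happen when $A$ has small factors.

\begin{exam}\label{ex:curve}
Let $\chi\geq2$. A very general curve of genus $\chi+1$ has a simple Jacobian, in which it has codimension $\chi$. So the bound in Theorem \ref{thmA} cannot be replaced by $\chi+1$.
\end{exam}

\begin{exam}
Let $L$ be an ample line bundle on $K$, with $\dim K\geq2$, such that $H^0(K,L)=\langle\theta_1,\theta_2\rangle$ is a pencil with smooth base scheme of codimension $2$. Let $u_1,u_2$ be a general basis of the $1$-forms on a curve $Y$ of genus $2$. Then
\[X=\{u_1\theta_1+u_2\theta_2=0\}\subset K\times Y\subset K\times JY\]
is smooth, and $\chi(X)=h^0(L)\cdot h^0(\omega_Y^{\otimes2})=6$, whatever the dimension of $K$. The fibration $X\to Y$ is as in Theorem \ref{thmC}(2), but its fibres are not all translates of one another.
\end{exam}

In the last example the divisors vary over a base of small dimension. This suggests the following statement for arbitrary $A$, which we have not been able to prove.

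\begin{qu}\label{qu}
Let $X\subset A$ be smooth of general type. Is there a quotient $A\to B$, with $\dim B$ bounded in terms of $\chi(X)$ alone, such that the general fibre of $X$ over its image in $B$ is an \'etale cover of a product of ample divisors in abelian varieties?
\end{qu}

\end{document}
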